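# Sublinear growth of $p$-ranks in class field towers, and the $p$-gradient of a group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in the $p$-class field tower of every number field, the $p$-rank of the class group grows sublinearly in the degree. The same holds in the maximal pro-$p$ extension unramified outside any finite set of places. This is the analogue, for these towers, of the vanishing of Iwasawa's $\mu$-invariant. The proof rests on a sharp strengthening of Schreier's inequality for pro-$p$ groups. The same inequality shows that the $p$-gradient of every infinite finitely generated residually-$p$ group equals its first $L^2$-Betti number.

## 1. Introduction

Fix a prime $p$. For a group $H$ put $d_p(H)=\dim\operatorname{Hom}(H,\mathbb F_p)$. For profinite groups, homomorphisms are continuous and subgroups are closed. If $H$ is pro-$p$, then $d_p(H)$ is its minimal number of generators. For a number field $F$, we write $\mathrm{Cl}(F)$ for the class group, $D_F$ for the discriminant, and $\mathrm{rd}_F=|D_F|^{1/[F:\mathbb Q]}$.

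For an open subgroup $U$ of a finitely generated pro-$p$ group $G$, put
$$\rho(U)=\frac{d_p(U)-1}{[G:U]}.$$
Schreier's inequality says that $\rho(V)\le\rho(U)$ when $V\le U$. The *rank gradient* of $G$ is $\mathrm{RG}(G)=\inf_U\rho(U)$. It is also the limit of $\rho(U)$ as $U$ shrinks to $1$, and it is nonnegative if $G$ is infinite.

### 1.1 The problem and earlier results

Let $K$ be a number field. Put $K_0=K$, and let $K_{n+1}$ be the Hilbert $p$-class field of $K_n$. The union $K_\emptyset$ of these fields is the maximal unramified pro-$p$ extension of $K$, and it can be infinite [GS]. How fast does $d_p\mathrm{Cl}(K_n)$ grow?

By Schreier's inequality the growth is at most linear in $[K_n:K]$. In a $\mathbb Z_p$-extension, linear growth of the $p$-rank is equivalent to $\mu>0$. Iwasawa conjectured that this never happens in the cyclotomic $\mathbb Z_p$-extension, and showed that it happens in some others [Iw].

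Hajir [Ha] constructed infinite unramified $p$-towers with linear growth. Hajir and Maire [HM] used such towers to bound the *mean exponent*
$$\mathbb M_A=\frac{\log_p|A|}{d_p(A)}$$
of the $p$-class groups $A$. These are specially constructed subtowers of $K_\emptyset/K$.

For the whole tower, and for its tamely ramified variants, the question is whether the Galois group has positive rank gradient. Hajir and Maire observe that this would bound the mean exponent [HM, §5.2]. For groups of Golod–Shafarevich type and cohomological dimension 2, they prove the lower bound $d_p(U)\ge(\log_p[G:U])^{2-\varepsilon}$ for infinitely many terms $U$ of the Zassenhaus filtration. To our knowledge, no upper bound better than linear was known.

In these Galois groups every open subgroup has finite abelianization. That alone does not decide the question, since Osin [Os] and Schlage-Puchta [SP] constructed groups with this property and positive rank gradient. Lackenby [La] proved that a finitely presented *abstract* group whose pro-$p$ completion has positive rank gradient is large. His argument is topological and does not apply to Galois groups.

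### 1.2 Arithmetic results

**Theorem A.** *Let $K$ be a number field and $n\ge1$. Every number field $F$ with $K_n\subseteq F\subseteq K_\emptyset$ satisfies*
$$d_p\mathrm{Cl}(F)\le 1+\frac{\log(2\,\mathrm{rd}_K)}{\log(n+1)}\,[F:\mathbb Q].$$

So if the tower is infinite, then $d_p\mathrm{Cl}(K_n)=o([K_n:K])$. Equivalently, $|\mathrm{Cl}(K_n)[p^k]|=|D_{K_n}|^{o(1)}$ for each fixed $k\ge1$.

For a finite set $S$ of places of $K$, let $K_S$ be the maximal pro-$p$ extension of $K$ unramified outside $S$.

**Theorem B.** *Let $L/K$ be an infinite Galois pro-$p$ extension of a number field. Let $F$ range over the directed set of its finite subextensions.*

1. *If only finitely many places ramify in $L/K$, then the limit*
$$s(L/K)=\lim_F\frac{d_p\mathrm{Cl}(F)}{[F:K]}$$
*exists. If moreover $L$ contains the Hilbert $p$-class field of every $F$, then $s(L/K)=0$. In particular, $s(K_S/K)=0$ whenever $K_S/K$ is infinite, whether the ramification is tame or wild.*
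2. *If $\mathrm{rd}_F$ is bounded, then $\mathrm{Gal}(L/K)$ is finitely generated and has rank gradient zero.*

Part 2 applies to all the infinite tame groups $\mathcal G_S^T$ of [HM], and to all their infinite quotients, because root discriminants are bounded in these extensions [HM, §2.3]. The examples of Iwasawa and Hajir show that the hypothesis on Hilbert class fields in part 1 cannot be dropped.

### 1.3 The group-theoretic inequality

**Theorem C.** *Let $G$ be a finitely generated pro-$p$ group. Suppose that $G^{\mathrm{ab}}=A\oplus B$, where $A\cong\bigoplus_{i=1}^t\mathbb Z/q_i$ is finite and each $q_i>1$. Let $N\le G$ be the preimage of $B$. Then*
$$d_p(N)-1\le[G:N]\Big(d_p(G)-1-\sum_{i=1}^t\frac1{q_i}\Big).$$
*In particular, if the $p$-class group of a number field $K$ is $A$, then*
$$d_p\mathrm{Cl}(K_1)\le1+|A|\Big(t-1-\sum_{i=1}^t\frac1{q_i}\Big).$$
*For every finite abelian $p$-group $A$, some number field attains this bound.*

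Without the sum, this is Schreier's inequality. For $B=0$ and $t=2$, it is Blackburn's bound $d_p([G,G])\le(q_1-1)(q_2-1)$ [Bl].

For $B=0$ the bound is also known when $G$ is generated by elements whose orders *in $G$* are the $q_i$; see Veretennikov [Ve]. In that case $G$ is a quotient of a free product of finite cyclic groups. Theorem C prescribes the orders only in $G^{\mathrm{ab}}$, which is the information that class field theory supplies.

### 1.4 The first $L^2$-Betti number

Let $\Gamma$ be a finitely generated abstract group, with pro-$p$ completion $\widehat\Gamma_p$. Its *$p$-gradient* is $\mathrm{RG}(\widehat\Gamma_p)$. Its *derived $p$-series* is given by $\Gamma_0=\Gamma$ and $\Gamma_{i+1}=\Gamma_i^p[\Gamma_i,\Gamma_i]$.

Lück [Lü1] proved that if $\Gamma$ is finitely presented and residually finite, then $b_1^{(2)}(\Gamma)$ is the limit of the normalized rational first Betti numbers of finite-index normal subgroups. This fails for finitely generated groups [LO].

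Ershov and Lück [EL] asked when rational coefficients can be replaced by $\mathbb F_p$. They proved that $b_1^{(2)}(\Gamma)\le\mathrm{RG}(\widehat\Gamma_p)$ for infinite finitely generated residually-$p$ groups. In higher degrees, mod $p$ and rational homology growth can differ [AOS]. We prove that the Ershov–Lück inequality is always an equality.

**Theorem D.** *Let $\Gamma$ be an infinite finitely generated group.*

1. *If $\Gamma$ is residually $p$, then along its derived $p$-series*
$$b_1^{(2)}(\Gamma)=\mathrm{RG}(\widehat\Gamma_p)=\lim_{i\to\infty}\frac{\dim H_1(\Gamma_i;\mathbb F_p)}{[\Gamma:\Gamma_i]}.$$
2. *If $\Gamma$ is residually finite, then*
$$\beta_p(\Gamma):=\liminf_U\frac{\dim H_1(U;\mathbb F_p)}{[\Gamma:U]}\le b_1^{(2)}(\Gamma),$$
*where $U$ ranges over the directed set of finite-index normal subgroups. Equality holds if $\Gamma$ is finitely presented, or if $\Gamma$ is virtually residually $p$.*

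**Corollary E.**

1. *A finitely generated group with positive $p$-gradient has a quotient with positive first $L^2$-Betti number. In particular, it does not have property (T).*
2. *Two finitely generated linear groups with isomorphic profinite completions have the same first $L^2$-Betti number.*
3. *Let $X$ be a finite connected $2$-complex, or a closed connected orientable smooth manifold of dimension $3$ or $4$. Suppose that $\pi_1X$ is infinite and residually $p$. Let $X_i$ be the covers given by its derived $p$-series. Then $b_j(X_i;\mathbb F_p)/\deg(X_i/X)\to b_j^{(2)}(\widetilde X)$ for every $j$.*

### 1.5 Scope

Our arithmetic results concern $p$-ranks. We do not prove that the logarithm of the $p$-class number is sublinear.

The method also requires a tower that contains enough abelian extensions of its own layers. It therefore proves neither Iwasawa's conjecture nor mod $p$ approximation along arbitrary chains of subgroups.

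## 2. A lemma on matrices of power series

**Lemma 2.1.** *Let $t\ge1$ and let $q_1,\dots,q_t$ be powers of $p$. Put*
$$\Lambda=\mathbb F_p[[X_1,\dots,X_t]],\qquad\mathfrak a=(X_1^{q_1},\dots,X_t^{q_t}),\qquad R=\Lambda/\mathfrak a.$$
*Let $J$ be a $t\times t$ matrix over $\Lambda$ such that*
$$\sum_{j=1}^tJ_{ij}X_j=X_i^{q_i}\qquad(1\le i\le t).\tag{1}$$
*Then the $\mathbb F_p$-linear map $J:R^t\to R^t$ has rank at least $\big(\sum_i1/q_i\big)\dim R$.*

*Proof.* Put $c=\dim(R^t/JR^t)/\dim R$. We must show that $c\le\sum_i(1-1/q_i)$.

**Step 1: the determinant.** We claim that
$$\det J\equiv\prod_iX_i^{q_i-1}\pmod{\mathfrak a}.\tag{2}$$
This is a classical fact about regular sequences (cf. [Wi]), and we include the proof.

Consider the Koszul complex $\bigwedge^\bullet(\Lambda^t)$ with $\partial e_j=X_j$. It is exact in positive degrees. Put $u_i=\sum_jJ_{ij}e_j$ and $v_i=X_i^{q_i-1}e_i$. By (1), $\partial u_i=\partial v_i=X_i^{q_i}$. Hence $u_i-v_i=\partial w_i$ for some $w_i$ of degree 2.

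Let $\eta$ be an exterior product of $t-1$ elements, each of which is some $u_j$ or $v_j$. Then $\partial\eta\equiv0$ modulo $\mathfrak a$. Also $w_i\wedge\eta=0$, since it has degree $t+1$. Applying $\partial$ gives
$$(u_i-v_i)\wedge\eta=-w_i\wedge\partial\eta\equiv0\pmod{\mathfrak a}.$$
Replacing the $u_i$ by the $v_i$ one at a time, we get $u_1\wedge\dots\wedge u_t\equiv v_1\wedge\dots\wedge v_t$. This is (2).

**Step 2: making the exponents equal.** Let $k$ be an algebraic closure of $\mathbb F_p$. Put $Q=\max_iq_i$ and $m_i=Q/q_i$. Embed $\Lambda$ in $\Lambda'=k[[Y_1,\dots,Y_t]]$ by $X_i\mapsto Y_i^{m_i}$. Then $\mathfrak a$ generates the ideal $\mathfrak b=(Y_1^Q,\dots,Y_t^Q)$.

The ring $\Lambda'/\mathfrak b$ has dimension $Q^t$ over $k$, and it is a free module over $k\otimes R$. So, with $M=(\Lambda')^t/J(\Lambda')^t$, we have
$$c=Q^{-t}\dim_kM/\mathfrak bM.\tag{3}$$

Let $f\in\Lambda'$ be the image of $\det J$. By (2), the monomial $\prod_iY_i^{Q-m_i}$ occurs in $f$ with coefficient 1. Hence $f\ne0$, and the least total degree $e$ of a monomial occurring in $f$ satisfies
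$$e\le\sum_i(Q-m_i)=Q\sum_i\Big(1-\frac1{q_i}\Big).\tag{4}$$

**Step 3: restriction to a general line.** Since $k$ is infinite, the degree-$e$ part of $f$ is nonzero on some line through the origin. Choose linear coordinates $Z_1,\dots,Z_t$ in which this line is the $Z_t$-axis. Then $f(0,\dots,0,Z_t)$ has valuation $e$ in $k[[Z_t]]$.

Over a discrete valuation ring, the length of the cokernel of a square matrix is the valuation of its determinant. Therefore
$$\dim_kM/(Z_1,\dots,Z_{t-1})M=e.$$
The module $\Lambda'/(Z_1^Q,\dots,Z_{t-1}^Q)$ has a filtration with $Q^{t-1}$ successive quotients, each isomorphic to $\Lambda'/(Z_1,\dots,Z_{t-1})$. Tensoring with $M$ is right exact, so
$$\dim_kM/(Z_1^Q,\dots,Z_{t-1}^Q)M\le Q^{t-1}e.$$
Each $Z_j$ is a linear form in the $Y_i$, and $Q$ is a power of the characteristic. Hence $Z_j^Q\in\mathfrak b$, and so $\dim_kM/\mathfrak bM\le Q^{t-1}e$. By (3) and (4),
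$$c\le e/Q\le\sum_i(1-1/q_i).\qquad\square$$

Step 3 is the familiar argument that bounds Hilbert–Kunz multiplicity by ordinary multiplicity.

## 3. Proof of Theorem C

We may assume $t\ge1$.

**Reduction to finite groups.** The Frattini subgroup $\Phi(N)$ is open and normal in $G$, and it is contained in $\Phi(G)$. Passing to $G/\Phi(N)$ leaves $d_p(G)$, $d_p(N)$ and $[G:N]$ unchanged. It replaces $G^{\mathrm{ab}}$ by $A\oplus B/pB$. So we may assume that $G$ is finite.

**The relations.** Put $d=d_p(G)$. Choose $g_1,\dots,g_t\in G$ lifting the standard generators of $A$. Choose $g_{t+1},\dots,g_d\in N$ lifting a minimal generating set of $B$. These $d$ elements generate $G$.

Let $\mathcal F$ be the abstract free group on $x_1,\dots,x_d$, and map it onto $G$ by $x_j\mapsto g_j$. For $i\le t$ we have $g_i^{q_i}\in[G,G]$. So the kernel contains an element
$$r_i=x_i^{q_i}c_i\qquad\text{with }c_i\in[\mathcal F,\mathcal F].$$
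The $x_j-1$ generate the augmentation ideal of $\mathbb Z[\mathcal F]$ as a left ideal. Thus we can write
$$r_i-1=\sum_{j=1}^da_{ij}(x_j-1),\qquad a_{ij}\in\mathbb Z[\mathcal F].\tag{5}$$
The $a_{ij}$ are the Fox derivatives of $r_i$.

With the notation of Lemma 2.1, define a ring homomorphism $\varphi:\mathbb Z[\mathcal F]\to\Lambda$ by
$$\varphi(x_j)=1+X_j\quad(j\le t),\qquad\varphi(x_j)=1\quad(j>t).$$
Since $\Lambda$ is commutative of characteristic $p$, we have $\varphi(r_i)=1+X_i^{q_i}$. Applying $\varphi$ to (5) shows that the matrix $J=(\varphi(a_{ij}))_{1\le i,j\le t}$ satisfies (1).

**Counting cocycles.** Identify $R$ with $\mathbb F_p[G/N]$, so that $g_j$ acts as multiplication by $\varphi(x_j)$. By Shapiro's lemma, $H^1(G,R)\cong H^1(N,\mathbb F_p)$. The coboundaries form a space isomorphic to $R/R^G$, which has dimension $|A|-1$. Hence
$$\dim Z^1(G,R)=d_p(N)+|A|-1.\tag{6}$$

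A cocycle $z$ is determined by $(z(g_1),\dots,z(g_d))\in R^d$. Its pullback to $\mathcal F$ gives a $\mathbb Z[\mathcal F]$-linear map $w-1\mapsto z(w)$ on the augmentation ideal. This map kills each $r_i-1$. So (5) gives
$$\sum_{j=1}^d\varphi(a_{ij})\,z(g_j)=0\qquad(1\le i\le t).$$
Thus $Z^1(G,R)$ embeds in the kernel of a linear map $R^d\to R^t$ whose restriction to the first $t$ coordinates is $J$. By Lemma 2.1,
$$\dim Z^1(G,R)\le|A|\Big(d-\sum_i\frac1{q_i}\Big).$$
Together with (6), this proves the inequality.

**Class groups and sharpness.** Take $G=\mathrm{Gal}(K_\emptyset/K)$ and $B=0$. By class field theory, $G^{\mathrm{ab}}$ and $N^{\mathrm{ab}}$ are the $p$-class groups of $K$ and $K_1$. This gives the bound for $d_p\mathrm{Cl}(K_1)$.

For sharpness, let $P=\mathbb Z/q_1*\dots*\mathbb Z/q_t$. Its commutator subgroup $P'$ is free, of index $|A|$. Since $\chi(P)=\sum_i1/q_i-(t-1)$, the rank of $P'$ is $1+|A|(t-1-\sum_i1/q_i)$. So the finite $p$-group $P/(P')^p[P',P']$ has abelianization $A$ and attains the bound. By Ozaki's theorem [Oz], every finite $p$-group is isomorphic to $\mathrm{Gal}(K_\emptyset/K)$ for some number field $K$. $\square$

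## 4. Rank gradient and the size of abelianizations

Let $H$ be a finitely generated abstract or pro-$p$ group. Write the pro-$p$ completion of $H^{\mathrm{ab}}$ as $\mathbb Z_p^b\oplus\bigoplus_i\mathbb Z/q_i$ with all $q_i>1$, and put
$$\tau(H)=\sum_i\frac1{q_i}.$$

Let $U$ be an open subgroup of a finitely generated pro-$p$ group $G$. Apply Theorem C to $U$, taking $A$ to be the torsion subgroup of $U^{\mathrm{ab}}$. We get an open subgroup $N\le U$ with
$$\rho(N)\le\rho(U)-\frac{\tau(U)}{[G:U]}.\tag{7}$$
If $U^{\mathrm{ab}}$ is finite, then $N=[U,U]$. Since $\rho(N)\ge\mathrm{RG}(G)$, we obtain the following.

**Proposition 4.1.** *For every open subgroup $U$ of a finitely generated pro-$p$ group $G$,*
$$\frac{\tau(U)}{[G:U]}\le\rho(U)-\mathrm{RG}(G).$$
*Hence $\tau(U)/[G:U]\to0$ as $U$ shrinks to $1$.* $\square$

So in every infinite finitely generated pro-$p$ group, the number of cyclic factors of $U^{\mathrm{ab}}$ of bounded order is $o([G:U])$.

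Now suppose that $U^{\mathrm{ab}}$ is finite and nontrivial, with mean exponent $\mathbb M$. The inequality of arithmetic and geometric means gives $\tau(U)\ge d_p(U)\,p^{-\mathbb M}$. So (7) implies
$$\rho([U,U])\le\big(1-p^{-\mathbb M}\big)\,\rho(U).\tag{8}$$

Positive rank gradient therefore forces the mean exponent to tend to infinity. In the arithmetic setting, as Hajir and Maire observed, it also forces the mean exponent to stay bounded. The next proposition makes this conflict quantitative. Write $G^{(n)}$ for the derived series, with $G^{(0)}=G$.

**Proposition 4.2.** *Let $G$ be a pro-$p$ group and $C>0$. Suppose that $|U^{\mathrm{ab}}|\le e^{C[G:U]}$ for every open subgroup $U$. Then $G$ is finitely generated, each $G^{(n)}$ is open, and*
$$\rho(U)\le\frac{C}{\log(n+1)}\qquad\text{for all }n\ge1\text{ and all open }U\le G^{(n)}.$$
*In particular, if $G$ is infinite then $\mathrm{RG}(G)=0$.*

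*Proof.* The group $G$ is finitely generated because $G^{\mathrm{ab}}$ is finite. The $G^{(j)}$ are open by induction. Put $\rho_j=\rho(G^{(j)})$. By Schreier's inequality it suffices to bound $\rho_n$.

We may assume $\rho_n>0$. Then $\rho_j>0$ for all $j\le n$. Put $y_j=C/\rho_j$, so that $y_0\le y_1\le\dots\le y_n$.

For $U=G^{(j)}$ with $j<n$, we have $d_p(U)\ge\rho_j[G:U]$. Hence the mean exponent of $U^{\mathrm{ab}}$ satisfies
$$p^{\mathbb M}=|U^{\mathrm{ab}}|^{1/d_p(U)}\le e^{y_j}.$$
By (8), $\rho_{j+1}\le(1-e^{-y_j})\rho_j$. Thus $y_{j+1}\ge y_j+y_je^{-y_j}$, and so
$$e^{y_{j+1}}\ge e^{y_j}\big(1+y_je^{-y_j}\big)=e^{y_j}+y_j.\tag{9}$$

Since $p^{d_p(G)}\le|G^{\mathrm{ab}}|\le e^C$, we have $y_0\ge\log2$. Hence $e^{y_1}\ge2$. If $n\ge2$, then (9) gives $e^{y_2}\ge2+2\log2>3$. From then on $y_j\ge1$, so each further step in (9) adds at least 1. Therefore $e^{y_n}\ge n+1$, as required. $\square$

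## 5. Number fields

We need two standard estimates.

**Lemma 5.1.** *Let $F$ be a number field of degree $m$.*

1. *$|\mathrm{Cl}(F)|\le(2\,\mathrm{rd}_F)^m$.*
2. *If $E/F$ is a finite abelian extension, then $[E:F]\le(2\,\mathrm{rd}_E)^{2m}$.*

*Proof.* (1) By Minkowski's theorem, every ideal class contains an integral ideal of norm at most $|D_F|^{1/2}$. Each such ideal contributes at least $|D_F|^{-1}$ to $\zeta_F(2)$. Hence
$$|\mathrm{Cl}(F)|\le|D_F|\,\zeta_F(2)\le|D_F|\,\zeta(2)^m\le2^m|D_F|.$$

(2) Let $\mathfrak f$ be the finite part of the conductor of $E/F$, and let $\mathfrak p$ divide $\mathfrak f$. The characters of $\mathrm{Gal}(E/F)$ whose conductor has smaller $\mathfrak p$-exponent than $\mathfrak f$ form a proper subgroup. So at least half of the characters have the full exponent at $\mathfrak p$.

By the conductor–discriminant formula, $\mathfrak f^{[E:F]}$ therefore divides $\mathfrak d_{E/F}^2$. The norm of $\mathfrak d_{E/F}$ is $(\mathrm{rd}_E/\mathrm{rd}_F)^{m[E:F]}$, so
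$$\mathrm N\mathfrak f\le(\mathrm{rd}_E/\mathrm{rd}_F)^{2m}.$$
The group $\mathrm{Gal}(E/F)$ is a quotient of the narrow ray class group modulo $\mathfrak f$. Using part 1,
$$[E:F]\le2^m\,|\mathrm{Cl}(F)|\,\mathrm N\mathfrak f\le(2\,\mathrm{rd}_E)^{2m}.\qquad\square$$

### Proof of Theorem A

Let $G=\mathrm{Gal}(K_\emptyset/K)$. If $U$ is an open subgroup with fixed field $F$, then $U^{\mathrm{ab}}$ is the $p$-class group of $F$, and $\mathrm{rd}_F=\mathrm{rd}_K$. By Lemma 5.1(1), Proposition 4.2 applies with
$$C=[K:\mathbb Q]\log(2\,\mathrm{rd}_K).$$
The fixed field of $G^{(n)}$ is $K_n$, and the theorem follows. $\square$

### Proof of Theorem B(2)

Let $G=\mathrm{Gal}(L/K)$, and let $\delta$ bound the root discriminants of the finite subextensions. By Lemma 5.1(2), for each open $U\le G$, every finite quotient of $U^{\mathrm{ab}}$ has order at most $(2\delta)^{2[K:\mathbb Q][G:U]}$. The same bound then holds for $U^{\mathrm{ab}}$ itself. Apply Proposition 4.2 with $C=2[K:\mathbb Q]\log(2\delta)$. $\square$

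### Proof of Theorem B(1)

**Existence of the limit.** We adapt the usual monotonicity argument for mod $p$ Betti numbers in $p$-covers (cf. [BLLS]).

Choose a finite set $S$ of places with $L\subseteq K_S$, and put $\mathcal G=\mathrm{Gal}(K_S/K)$. For each $v\in S$ fix an inertia subgroup $I_v\le\mathcal G$; at an infinite place this means a decomposition group. For a finite discrete $\mathbb F_p[\mathcal G]$-module $M$, put
$$Z(M)=\big\{(z,(m_v)_{v\in S})\in Z^1(\mathcal G,M)\times M^S:\ z(g)=gm_v-m_v\text{ for all }v\in S,\ g\in I_v\big\}.$$
The functors $M\mapsto Z(M)$ and $M\mapsto M^{I_v}$ are left exact.

Let $H^1_{\mathrm{ur}}(M)\subseteq H^1(\mathcal G,M)$ consist of the classes that vanish on every $I_v$. The projection $(z,(m_v))\mapsto z$ has kernel $\bigoplus_vM^{I_v}$. Its image consists of the cocycles whose class lies in $H^1_{\mathrm{ur}}(M)$. Hence
$$\dim Z(M)=\dim H^1_{\mathrm{ur}}(M)+\dim M-\dim M^{\mathcal G}+\sum_{v\in S}\dim M^{I_v}.$$

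Take $M=M_F:=\mathbb F_p[\mathcal G/U]$, where $U=\mathrm{Gal}(K_S/F)$. Shapiro's lemma and the double coset formula identify $H^1_{\mathrm{ur}}(M_F)$ with the homomorphisms $U\to\mathbb F_p$ that vanish on all the groups $U\cap gI_vg^{-1}$. These are the everywhere unramified characters. Since $K_S$ contains the Hilbert $p$-class field of $F$, they form a space of dimension $d_p\mathrm{Cl}(F)$. Thus
$$d_p\mathrm{Cl}(F)=\dim Z(M_F)-\sum_{v\in S}\dim M_F^{I_v}-[F:K]+1.\tag{10}$$

Suppose $F\subseteq F'$, and let $U'\le U$ correspond to $F'$. All composition factors of the $U$-module $\mathbb F_p[U/U']$ are trivial, because $U$ is pro-$p$. Inducing to $\mathcal G$, we see that $M_{F'}$ has a filtration with $[F':F]$ successive quotients, each isomorphic to $M_F$.

By left exactness, the nonnegative quantities
$$\frac{\dim Z(M_F)}{[F:K]}\qquad\text{and}\qquad\frac{\dim M_F^{I_v}}{[F:K]}$$
do not increase as $F$ grows. They therefore converge. By (10), the limit $s(L/K)$ exists.

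**Vanishing.** Suppose that $L$ contains the Hilbert $p$-class field of each finite subextension. Fix $F$. Then all the layers $F_n$ of the $p$-class field tower of $F$ lie in $L$. Theorem A, applied with base field $F$, gives
$$\frac{d_p\mathrm{Cl}(F_n)}{[F_n:K]}\le\frac1{[F:K]}+\frac{[K:\mathbb Q]\log(2\,\mathrm{rd}_F)}{\log(n+1)}.$$
For large $n$ the right side is at most $2/[F:K]$. Since $F$ is arbitrary, $F_n\supseteq F$, and the limit exists, we conclude that $s(L/K)=0$. $\square$

**Remark 5.2.** Let $S$ contain the primes above $p$. Then $K_S$ contains the cyclotomic $\mathbb Z_p$-extension $F^{\mathrm{cyc}}$ of each of its finite subextensions $F$. Applying Theorem B(1) for $K_S/K$ to the layers of $F^{\mathrm{cyc}}/F$ gives
$$s(F^{\mathrm{cyc}}/F)=o([F:K])\qquad\text{as }F\text{ exhausts }K_S.$$
Iwasawa's conjecture predicts that $s(F^{\mathrm{cyc}}/F)=0$. This asymptotic consequence of it thus holds unconditionally over every number field.

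## 6. $L^2$-Betti numbers

A *residual chain* in $\Gamma$ is a descending sequence of finite-index normal subgroups with trivial intersection.

Let $\Gamma=\langle x_1,\dots,x_d\mid r_1,r_2,\dots\rangle$ be infinite, let $(\Gamma_i)$ be a residual chain, and put $N_i=[\Gamma:\Gamma_i]$. Let $Y_m$ be the presentation complex of $\langle x_1,\dots,x_d\mid r_1,\dots,r_m\rangle$. Its fundamental group maps onto $\Gamma$. Let $Y_{m,i}$ be the cover of $Y_m$ corresponding to $\Gamma_i$. Let $\ell_m$ be the first $L^2$-Betti number of the regular $\Gamma$-cover of $Y_m$.

We use the following published facts.

* **(L1)** For each $m$, we have $b_1(Y_{m,i};\mathbb Q)/N_i\to\ell_m$. In particular, if $\Gamma$ is finitely presented, then $b_1(\Gamma_i;\mathbb Q)/N_i\to b_1^{(2)}(\Gamma)$. This is Lück's approximation theorem ([Lü1], [Lü2, Theorem 13.3]), which holds in every degree for finite complexes.
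* **(L2)** We have $\ell_m\to b_1^{(2)}(\Gamma)$ as $m\to\infty$. This follows from the continuity of von Neumann dimension under directed unions ([Lü2, Theorem 6.7]; see [EL, §2]).
* **(L3)** If every $N_i$ is a power of $p$, then $b_1^{(2)}(\Gamma)\le\lim_id_p(\Gamma_i)/N_i$ [EL, Theorem 1.6].

**Proposition 6.1.** *If $\tau(\Gamma_i)/N_i\to0$, then $\limsup_id_p(\Gamma_i)/N_i\le b_1^{(2)}(\Gamma)$.*

*Proof.* We first recall the standard bound on torsion in the homology of covers:
$$\log_p|H_1(Y_{m,i};\mathbb Z)_{\mathrm{tors}}|\le c_mN_i,\qquad\text{where }c_m=\sum_{j\le m}\log_p\max(1,|r_j|).\tag{11}$$
Here $|r_j|$ is the word length. The torsion subgroup in (11) is that of the cokernel of the cellular boundary map $\partial_2$. Its order divides every minor of $\partial_2$ whose size is the rank of $\partial_2$, and one such minor is nonzero. For each $j\le m$, the matrix of $\partial_2$ has $N_i$ columns, each of $\ell^1$-norm at most $|r_j|$. Hadamard's inequality now gives (11).

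For a finitely generated abelian group $H$ and $k\ge1$, put $t_k(H)=\dim p^kH/p^{k+1}H$. This is the rank of $H$ plus the number of its finite $p$-primary cyclic factors of order greater than $p^k$. It does not increase on passing to a quotient.

The group $H_1(Y_{m,i};\mathbb Z)$ maps onto $\Gamma_i^{\mathrm{ab}}$. So (11) gives
$$t_k(\Gamma_i^{\mathrm{ab}})\le b_1(Y_{m,i};\mathbb Q)+c_mN_i/k.$$
The number of $p$-primary cyclic factors of $\Gamma_i^{\mathrm{ab}}$ of order at most $p^k$ is at most $p^k\tau(\Gamma_i)$. Hence
$$\frac{d_p(\Gamma_i)}{N_i}\le\frac{b_1(Y_{m,i};\mathbb Q)}{N_i}+\frac{c_m}k+p^k\,\frac{\tau(\Gamma_i)}{N_i}.$$
Let $i\to\infty$, using (L1) and the hypothesis. Then let $k\to\infty$. Finally let $m\to\infty$, using (L2). $\square$

### Proof of Theorem D

(1) The derived $p$-series $(\Gamma_i)$ is a residual chain. The closures $U_i$ of the $\Gamma_i$ in $G=\widehat\Gamma_p$ form the Frattini series of $G$, which is a basis of neighbourhoods of 1. Moreover $U_i$ has index $N_i$ and is the pro-$p$ completion of $\Gamma_i$. So $d_p(U_i)=d_p(\Gamma_i)$ and $\tau(U_i)=\tau(\Gamma_i)$.

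It follows that $d_p(\Gamma_i)/N_i\to\mathrm{RG}(G)$. By Proposition 4.1, $\tau(\Gamma_i)/N_i\to0$. Proposition 6.1 then gives $\mathrm{RG}(G)\le b_1^{(2)}(\Gamma)$. The reverse inequality is (L3).

(2) Let $(W_i)_{i\ge1}$ be a chain that is cofinal among the finite-index normal subgroups of $\Gamma$. We construct another cofinal chain $(\Gamma_i)$, starting from $\Gamma_0=\Gamma$.

Given $\Gamma_{i-1}$, put $V=W_i\cap\Gamma_{i-1}$. Apply Proposition 4.1 to $\widehat V_p$, which may be finite. It shows that some term $\Gamma_i$ of the derived $p$-series of $V$ satisfies
$$\tau(\Gamma_i)\le[V:\Gamma_i]/i.$$
This subgroup is characteristic in $V$, hence normal in $\Gamma$. Proposition 6.1 applies to the resulting chain, and gives $\beta_p(\Gamma)\le b_1^{(2)}(\Gamma)$.

Suppose that $\Gamma$ is finitely presented. Choose a cofinal chain along which the lower limit $\beta_p(\Gamma)$ is attained. Since $b_1(U;\mathbb Q)\le d_p(U)$ for every $U$, (L1) gives $b_1^{(2)}(\Gamma)\le\beta_p(\Gamma)$.

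Suppose instead that $\Gamma$ is virtually residually $p$. Then every sufficiently small $U$ is residually $p$. By part 1 and the multiplicativity of $L^2$-Betti numbers,
$$[\Gamma:U]\,b_1^{(2)}(\Gamma)=b_1^{(2)}(U)=\mathrm{RG}(\widehat U_p)\le d_p(U)-1.$$
So again $b_1^{(2)}(\Gamma)\le\beta_p(\Gamma)$. $\square$

### Proof of Corollary E

(1) The image of $\Gamma$ in $\widehat\Gamma_p$ is infinite and residually $p$, and it has the same pro-$p$ completion as $\Gamma$. By Theorem D(1), its first $L^2$-Betti number is positive. Property (T) passes to quotients and forces the first $L^2$-Betti number to vanish [BV].

(2) Let $\Gamma$ and $\Delta$ be the two groups. We may assume that they are infinite. A finitely generated linear group is virtually residually $p$ for some prime $p$ [We, Chapter 4], and in particular is residually finite. Choose such a prime for $\Gamma$. The invariant $\beta_p$ depends only on the profinite completion. So Theorem D(2) gives
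$$b_1^{(2)}(\Gamma)=\beta_p(\Gamma)=\beta_p(\Delta)\le b_1^{(2)}(\Delta).$$
Exchanging the two groups, and choosing a prime suited to $\Delta$, gives equality.

(3) Put $\varepsilon_j(i)=b_j(X_i;\mathbb F_p)-b_j(X_i;\mathbb Q)$. By Lück's theorem, it suffices to show that $\varepsilon_j(i)=o(\deg(X_i/X))$ for every $j$.

This is trivial for $j=0$. For $j=1$ it follows from Theorem D(1) and (L1). For a manifold of dimension $n$, Poincaré duality gives it for $j=n$ and $j=n-1$. At most the degree $j=2$ remains. That case follows from $\sum_j(-1)^j\varepsilon_j(i)=0$, which holds because the Euler characteristic does not depend on the field. $\square$
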